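# Sprinkling and monotonicity for random regular graphs of all degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sprinkling conjecture of Isaev, McKay, Southwell and Zhukovskii: the edge-disjoint union of two random regular graphs is asymptotically a uniform random regular graph whenever its degree tends to infinity. We also prove the monotonicity conjecture of Gao, Isaev and McKay for all degrees. The main tool is an asymptotic count of edge-colourings of $K_n$ with prescribed near-regular colour degrees, in which sparse and dense colours may be mixed. This count also proves the Hasheminezhad–McKay conjecture for every fixed number of factors.

## 1. Results

Degrees may depend on $n$. Whenever a $d$-regular graph on $[n]$ is mentioned, $dn$ is assumed even. Let $\mathcal G(n,d)$ be the uniform $d$-regular graph. Let $\mathcal G(n,a)\oplus\mathcal G(n,b)$ be the union of independent samples conditioned to be edge-disjoint. A *factorisation of type* $(d_0,\dots,d_k)$ is an ordered partition of $K_n$ into spanning regular graphs with these positive degrees.

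**Theorem 1 (sprinkling).** Fix $k\ge0$, and let $(H,B,C_1,\dots,C_k)$ be a uniform factorisation of type $(a,b,c_1,\dots,c_k)$. If $a+b\to\infty$, then $(H\cup B,C_1,\dots,C_k)$ is within total variation distance $o(1)$ of a uniform factorisation of type $(a+b,c_1,\dots,c_k)$. In particular,
$$d_{\rm TV}\big(\mathcal G(n,a)\oplus\mathcal G(n,b),\ \mathcal G(n,a+b)\big)\to0 .$$

The last assertion is Conjecture 1.2 of Isaev, McKay, Southwell and Zhukovskii [10]. As noted there, it implies their Conjecture 1.1, and the condition $a+b\to\infty$ cannot be dropped.

**Theorem 2 (monotonicity).** Let $0\le d_1\le d_2\le n-1$, with $(d_1,d_2)\notin\{(1,2),(n-3,n-2)\}$. There is a coupling of $G_1\sim\mathcal G(n,d_1)$ and $G_2\sim\mathcal G(n,d_2)$ with $\mathbb P(G_1\subseteq G_2)\to1$.

This is Conjecture 1.2 of Gao, Isaev and McKay [6].

Both theorems rest on an enumeration result. A *degree matrix* $D=(x_{vi})$, with $v\in[n]$ and $0\le i<q$, has nonnegative integer entries, row sums $n-1$ and even column sums $nd_i=2m_i$. Let $Z(D)$ be the number of edge-colourings of $K_n$ in which each $v$ has degree $x_{vi}$ in colour $i$. Write $x_v$ for row $v$, and put $N=\binom n2$, $\lambda_i=d_i/(n-1)$ and
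$$A(D)=\frac{\binom{N}{m_0,\dots,m_{q-1}}}{\binom{2N}{2m_0,\dots,2m_{q-1}}}\prod_v\binom{n-1}{x_v},\qquad R(D)=\frac{Z(D)}{A(D)},$$
$$\zeta_{vi}=\frac{x_{vi}-d_i}{\sqrt{d_i}},\qquad \Sigma=\frac1n\sum_v\zeta_v\zeta_v^{\mathsf T},\qquad \varphi(D)=\frac{q-1-\operatorname{tr}(\Sigma^2)}4 .$$

**Theorem 3 (enumeration).** There are absolute constants $\varepsilon,C>0$ with the following property. Fix $q$ and let $\log^4n\le L\le n^\varepsilon$. If $d_i\ge1/L$ and $|\zeta_{vi}|\le L$ for all $v,i$, then
$$Z(D)=A(D)\exp\big(\varphi(D)+O_q(L^Cn^{-1/2})\big).$$

Taking $\Sigma=0$ and using Stirling's formula gives the following.

**Corollary 4.** For fixed $k$, the number of factorisations of any type $(d_0,\dots,d_k)$ is
$$\big(1+O(n^{-1/2+o(1)})\big)\,2^{k/2}e^{k/4}\Big(\prod_i\lambda_i^{\lambda_i}\Big)^{\binom n2}\binom{n-1}{d_0,\dots,d_k}^{n}.$$

Hasheminezhad and McKay [7] conjectured this asymptotic formula for $k=o(n)$. We do not treat growing $k$. The cases $k\le2$ give the formula conjectured in [10] for the expected number of regular factors of $\mathcal G(n,d)$.

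### Previous results

*Sprinkling.* The conjecture was proved in [10] in three ranges:

- $a=1$ and $b=o(n^{1/3})$, using work of Gao [5];
- $\min\{a,b,n-a-b\}\gg n/\log n$;
- $a^2(n/\min\{b,n-b\})^{2a}\le\frac13\log n$.

For even $n$ and $a+b=O(n^{1/10})$, Hollom, Lichev, Mond, Portier and Wang [8] showed that the law of the union asymptotically depends only on $a+b$ when $a,b\to\infty$. They did not identify this law. Adler and Haber [1] recently found the second moment and limit law of the number of regular factors of $\mathcal G(n,d)$ for fixed $d$.

*Monotonicity.* The known cases include:

- $d_1=1$, and $d_2=d_1+1$ with $1\ll d_1\ll n^{1/3}$ (see [5]);
- $\log^7n\ll d_1=O(n^{1/7}/\log n)$ [5];
- $n$ even, $3\le d_1\le n^{1/7}/\log n$ and $d_2\to\infty$ [8];
- $\min\{d_1,d_2-d_1\}\gg n/\log n$ [10].

The sandwich theorem [2] applies when $d_1\gg\log n$ and $d_2/d_1$ is bounded away from $1$.

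*Enumeration.* The asymptotic formula for two colours is due to McKay and Wormald [12] and Liebenau and Wormald [11]. For $k\ge2$, the formula of Corollary 4 was proved in [7] in several ranges where all but at most two factors are sparse. It was proved in [10] for three factors of degree $\gg n/\log n$. Isaev and McKay [9] count factors of polynomially large degree in a dense host graph.

### Method

We follow the idea of Gao [4]. One organises a second moment by overlaps, estimates ratios of neighbouring counts by switchings without knowing the counts, and recovers the missing constant from a known total. In a regular host graph, the overlap must be recorded at every vertex, so the counts are the numbers $Z(D)$.

Liebenau and Wormald [11] applied ratios, iterative refinement and normalisation to degree sequences. Our ratio estimate comes from a weighted switching between two vertices (Lemma 6), which needs no sparsity assumption. The two-vertex resampling behind it is a coloured form of the Curveball trade [3].

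## 2. Conventions and codegrees

In Sections 2–4, fix $q\ge2$ and $\gamma>0$. Call $D$ *balanced* if $d_0\ge\gamma n$, and $d_i\ge1/L$ and $|\zeta_{vi}|\le L$ for all $v$ and all $i\ne0$. It suffices to prove Theorem 3 for balanced matrices: let $0$ be the most frequent colour and take $\gamma=1/(2q)$.

We write $\tilde O(x)$ for $O(L^Cx)$, where the exponent $C$ is absolute and the implied constant may depend on $q$ and $\gamma$. Finitely many exponents occur. We take $\varepsilon$ so small that each $L^C$ is at most $n^{1/100}$. Thus $\varepsilon$ does not depend on $q$, which matters in Section 5. A quantity is *negligible* if it is $O(e^{-c\log^2n})$ for some constant $c>0$. For balanced $D$ we freely use
$$\zeta_{v0}=O(L),\qquad 1=\tilde O(\sqrt{d_i}),\qquad x_{vi}+1=\tilde O(d_i),\qquad d_i=\tilde O(x_{vi}+1).$$

For $i\neq0$, the *move* $(u,v,i)$ replaces $x_u$ and $x_v$ by $x_u-e_i+e_0$ and $x_v+e_i-e_0$. A *run* repeats one move at most $2L\sqrt{d_i}$ times. Two balanced matrices with the same column sums are joined, through balanced matrices, by at most $qn$ runs. Indeed, move colour $i$ from a vertex above its target to one below its target until one of them is correct, and repeat. This uses $\frac12\sum_v|x_{vi}-x'_{vi}|$ moves of colour $i$.

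Let $c$ be a colouring and let $u\ne v$. The *column* at $w\notin\{u,v\}$ is the pair $(c(uw),c(vw))$. Let $M_{ij}=M_{ij}(u,v)$ be the number of columns equal to $(i,j)$, and put $\mu_{ij}=d_id_j/n$. To *flip* a column is to exchange its entries. Flips preserve $x_u+x_v$ and all other rows of the degree matrix. An *orbit* is an equivalence class of colourings under flips. When $Z(D)>0$, the symbols $\mathbb P_D$ and $\mathbb E_D$ refer to a uniform colouring with matrix $D$.

Suppose all columns are flipped independently with probability $1/2$. Then the variables $B_{ij}=M_{ij}-M_{ji}$, $i<j$, are independent sums of $s_{ij}=M_{ij}+M_{ji}$ random signs. If $|\beta_{ij}|\le s_{ij}$ and $\beta_{ij}\equiv s_{ij}\pmod2$, the entropy bound for binomial coefficients gives
$$\mathbb P(B=\beta)\ge n^{-q^2}\exp\Big(-\sum_{i<j}\beta_{ij}^2/s_{ij}\Big),\qquad 0/0:=0.\tag{1}$$

**Lemma 5.** Let $D$ be balanced with $Z(D)>0$.

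(a) Outside an event of negligible probability, $M_{ij}(u,v)=\mu_{ij}+\tilde O(1+\sqrt{\mu_{ij}})$ for all $u\ne v$ and all $i,j$.

(b) We have $\mathbb P_D(c(uv)=j)=\tilde O(d_j/n)$, $\ \mathbb E_DM_{ij}=\tilde O(\mu_{ij})$ and $\mathbb E_D|M_{ij}-\mu_{ij}|=\tilde O(\sqrt{\mu_{ij}})$.

*Proof.* (a) Given its orbit at $u,v$, the colouring is obtained by independent flips conditioned on
$$\sum_jB_{ij}=x_{ui}-x_{vi}\quad\text{for all }i.\tag{2}$$
Let $p(u,v)$ be the probability of (2) under independent flips. It is a function of the orbit. Put $\kappa=L+\max_{u,v}\log(1/p(u,v))$.

Let $z\notin\{u,v\}$. Under independent flips, $M_{ij}(z,u)-M_{ij}(z,v)$ is $O(1)$ plus a sum of random signs. The number of signs is determined by the orbit and is at most $M_{ij}(z,u)+M_{ij}(z,v)$. Apply Hoeffding's inequality and divide by $p(u,v)$. With probability $1-O(n^3e^{-L})$, for all indices,
$$\sqrt{M_{ij}(z,u)}-\sqrt{M_{ij}(z,v)}=O(\sqrt\kappa).$$
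The average of $M_{ij}(z,v)$ over $v\neq z$ is
$$\frac1{n-1}\sum_{w:\,c(zw)=i}(x_{wj}-\mathbf 1_{i=j})=\mu_{ij}+\tilde O(\sqrt{\mu_{ij}}).$$
Hence, on this event,
$$M_{ij}(z,u)=\mu_{ij}+\tilde O(\sqrt{\kappa\mu_{ij}}+\kappa)\quad\text{for all indices}.\tag{3}$$
We show deterministically that (3) forces $\kappa=\tilde O(1)$.

Call $j\ne0$ *weak* if $d_j<L^3$, or if $M_{j0}(u,v)<\mu_{j0}/2$ for some $u,v$. Let $\delta$ be the largest $d_j$ of a weak colour, or $0$ if there is none. Put $J=\{0\}\cup\{j:d_j>\delta\}$.

Fix $u,v$, and view the actual array $B$ as a flow between colours with divergences (2). We modify it to a flow $\beta$ with the same parities and divergences. Contract $J$ to one node, keeping parallel edges. While some directed cycle carries at least $2$ on each of its edges, subtract $2$ around it. At the end, the edges carrying at least $2$ form an acyclic flow whose divergences are $O(1+L\sqrt\delta)$. So every edge not inside $J$ has $|\beta_{ij}|=O(1+L\sqrt\delta)$, and still $|\beta_{ij}|\le s_{ij}$.

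Inside $J\setminus\{0\}$, choose $|\beta_{ij}|\le1$ with the correct parity. For $j\in J\setminus\{0\}$, define $\beta_{j0}$ by equation (2) at $j$. Its parity is then correct, and (2) at $0$ follows by summation. Since $j$ is not weak,
$$|\beta_{j0}|=O(L\sqrt{d_j})\le\gamma d_j/2\le s_{j0}.$$
These last edges contribute $O(L^2)$ to the sum in (1). Each other edge contributes at most $|\beta_{ij}|$. Thus $\kappa=\tilde O(1+\sqrt\delta)$.

If $\delta\ge L^3$, apply (3) to $M_{j0}$ for a weak colour with $d_j=\delta$. This gives $\delta=\tilde O(\kappa)=\tilde O(\sqrt\delta)$. In all cases $\delta=\tilde O(1)$, so $\kappa=\tilde O(1)$.

(b) Call a colouring *good* if it satisfies (a), and call a colour $k$ *heavy* if $d_k\ge n^{2/3}$. In a good colouring, $M_{kl}=(1+o(1))\mu_{kl}$ for heavy $k,l$.

Fix distinct $z,u,w$ and a good colouring with $c(zw)=i$ and $c(uw)=j$. Choose an ordered edge $(v,w')$ of colour $j$, disjoint from $\{z,u,w\}$, such that $k=c(vw)$ and $l=c(uw')$ are heavy. There are $nd_j-\tilde O(n^{2/3}d_j)$ choices. For the pair $u,v$, flip the column $(j,k)$ at $w$, the column $(l,j)$ at $w'$, and one further column of type $(k,l)$. This preserves $D$ and $c(zw)$. Give the operation weight $1/\mu_{kl}$. The total weight leaving the colouring is at least $nd_j/2$.

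In the resulting colouring, $vw$ and $uw'$ have colour $j$. So it arises from $\tilde O(d_j^2)$ pairs $(v,w')$. Each pair determines $k,l$ and leaves at most $2\mu_{kl}$ possibilities for the third column. Therefore
$$\mathbb P_D(\text{good},\ c(zw)=i,\ c(uw)=j)=\tilde O(d_j/n)\,\mathbb P_D(c(zw)=i).$$
Summing over $i$ gives the first bound, and summing over $w$ gives the second. The third follows from (a) if $\mu_{ij}\ge1$, and from the second bound otherwise. ∎

## 3. The weighted switching

**Lemma 6.** Let $D,D'$ be balanced, where $D'$ is obtained from $D$ by the move $(u,v,i)$ and $Z(D)>0$. Then
$$R(D')/R(D)=1+\tilde O\big((nd_i)^{-1/2}\big).$$
Moreover, the laws of the orbit at $u,v$ under $\mathbb P_D$ and $\mathbb P_{D'}$ have total variation distance $\tilde O((nd_i)^{-1/2})$.

*Proof.* Each of the following operations turns a colouring with matrix $D$ into one with matrix $D'$.

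- Flip a column $(i,0)$, with weight $1+M_{ii}/(M_{0i}+1)$.
- For $j\notin\{0,i\}$, flip a column $(i,j)$ and a column $(j,0)$, with weight $1/(M_{0j}+1)$.

Each denominator is the value of the corresponding count after the operation. So the total weight leaving a $D$-colouring, and the total weight entering a $D'$-colouring, are respectively
$$U=M_{i0}+\sum_{j\ne0}\frac{M_{ij}M_{j0}}{M_{0j}+1},\qquad U'=M_{0i}+\sum_{j\ne0}M_{ji}\mathbf 1_{M_{0j}>0}.$$
Hence, for every orbit $\mathcal O$,
$$\sum_{c\in\mathcal O\text{ with matrix }D}U(c)=\sum_{c\in\mathcal O\text{ with matrix }D'}U'(c).\tag{4}$$

Let $x$ denote the entries of $D$, and put $\theta=x_{ui}/(x_{u0}+1)$. We have $\sum_jM_{ij}=x_{ui}-\mathbf 1_{c(uv)=i}$ and $\sum_{j\ne0}(M_{j0}-M_{0j})=x_{v0}-x_{u0}$. These give the exact identity
$$U=\theta x_{v0}-(q-2)\theta-\mathbf 1_{c(uv)=i}+\sum_{j\ne0}\big(M_{ij}-\theta(M_{0j}+1)\big)\frac{M_{j0}-M_{0j}-1}{M_{0j}+1}.$$
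On the event of Lemma 5(a), the last fraction is $\tilde O(d_j^{-1/2})$. Since $\theta=d_i/d_0+\tilde O(\sqrt{d_i}/n)$, on that event we also have $\theta(M_{0j}+1)=\mu_{ij}+\tilde O(\sqrt{\mu_{ij}})$. Lemma 5(b) now gives
$$\mathbb E_D|U-\theta x_{v0}|=\tilde O(\sqrt{d_i/n})\le\eta\,\theta x_{v0}$$
for some $\eta=\tilde O((nd_i)^{-1/2})=o(1)$. Here we used $x_{ui}\ge1$. In particular $Z(D')>0$, by (4).

Under $\mathbb P_{D'}$,
$$U'=x_{vi}+1-\mathbf 1_{c(uv)=i}-\sum_{j\ne0}M_{ji}\mathbf 1_{M_{0j}=0}.$$
On the event of Lemma 5(a), $M_{0j}=0$ forces $d_j=\tilde O(1)$. So, enlarging $\eta$ if necessary,
$$\mathbb E_{D'}|U'-(x_{vi}+1)|=\tilde O(d_i/n)\le\eta(x_{vi}+1).$$
Finally, $\theta x_{v0}A(D)=(x_{vi}+1)A(D')$. Dividing (4) by this number yields
$$\sum_{\mathcal O}\big|R(D)\mathbb P_D(\mathcal O)-R(D')\mathbb P_{D'}(\mathcal O)\big|\le\eta\,\big(R(D)+R(D')\big).$$
Both assertions follow. ∎

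Fix the column sums of a balanced matrix. In a uniform colouring with $m_i$ edges of colour $i$, each $x_{vi}$ is hypergeometric with mean $d_i$. By Chernoff's bound, the matrix is balanced except with probability $O(ne^{-c\sqrt L})$. Thus
$$\sum_{D\text{ balanced}}Z(D)=(1-\text{negligible})\binom N{m_0,\dots,m_{q-1}}.\tag{5}$$
In particular, some balanced $D$ with these column sums has $Z(D)>0$. By Lemma 6 and connectivity under moves, *every* balanced matrix has $Z(D)>0$.

## 4. Proof of Theorem 3

For $\rho\in\{\frac12,1\}$, let $\mathrm P(\rho)$ be the following statement:

> Every move of colour $i$ between balanced matrices changes $\log R$ by $\tilde O(n^{-\rho}d_i^{-1/2})$.

Lemma 6 proves $\mathrm P(\frac12)$. We improve it by deleting vertices.

### 4.1 Deleting one or two vertices

We either delete one vertex $u$, or delete two vertices $u,v$ and prescribe $\alpha=c(uv)$. An *array* $\omega=(\omega_w)$ lists, for each remaining vertex $w$, the colours of its edges to the deleted vertices. It has one row for each deleted vertex. Let $Q$ be the product measure on arrays given, in the two cases, by
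$$Q(\omega_w=i)=\frac{x_{wi}}{n-1},\qquad Q\big(\omega_w=(i,j)\big)=\frac{x_{wi}(x_{wj}-\mathbf 1_{i=j})}{(n-1)(n-2)}.$$
Let $\Omega$ be the set of arrays of positive probability whose total colour counts are $x_u$ in the first case, and $x_u+x_v-2e_\alpha$ in the second.

For $\omega\in\Omega$, let $D_\omega$ be the matrix of degrees still required on the remaining vertices. Its column sums are even and do not depend on $\omega$. Its column averages are $d_i(1+\tilde O(1/n))$ and are within $O(1)$ of $d_i$. So $D_\omega$ is balanced with parameters $2L$ and $\gamma/2$. We pass to such matrices at most twice in succession, so this change of parameters is harmless. By the definition of $A$,
$$Z(D_\omega)=K\,Q(\omega)\,e^{f(\omega)},\qquad f(\omega):=\log R(D_\omega),\tag{6}$$
where $K$ does not depend on $\omega$.

When two vertices are deleted, $Q,\Omega,K,f$ depend on $x_u,x_v$ only through $x_u+x_v$. Also $f$ is invariant under flips.

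**Lemma 7.** Assume $\mathrm P(\rho)$. There is a number $\bar f$ with the following properties for every $\mathcal E\subseteq\Omega$ with $Q(\mathcal E)\ge e^{-\tilde O(1)}$.

(i) $\sum_{\omega\in\mathcal E}Z(D_\omega)=(1+\tilde O(n^{-\rho}))Ke^{\bar f}Q(\mathcal E)$.

(ii) Put $g=e^{\bar f-f}$. Under the law on $\mathcal E$ proportional to $Z(D_\omega)$, the expectation of $|g-1|\mathbf 1_{|g-1|>\xi}$ is negligible for some $\xi=\tilde O(n^{-\rho})$.

*Proof.* By $\mathrm P(\rho)$ there are $\eta_i=\tilde O(n^{-\rho}d_i^{-1/2})$, with $\eta_0=0$, such that on $\Omega$
$$|f(\omega)-f(\omega')|\le\sum_{w:\,\omega_w\ne\omega'_w}\big(\ell(\omega_w)+\ell(\omega_w')\big).$$
Here $\ell(\omega_w)$ is the sum of $\eta_i$ over the entries $i$ of $\omega_w$. The right side is a metric. So $f$ extends to all arrays with the same bound, by the formula $\min_{\omega'\in\Omega}(f(\omega')+\operatorname{dist}(\omega,\omega'))$. Put $\bar f=\mathbb E_Qf$.

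The Doob martingale increment at $w$ is at most $\ell(\omega_w)+\mathbb E_Q\ell(\omega_w)$ in absolute value. Moreover,
$$\sum_w\mathbb E_Q\ell(\omega_w)^2=O\Big(\sum_i d_i\eta_i^2\Big)=\tilde O(n^{-2\rho}).$$
So, for some $\xi_1=\tilde O(n^{-\rho})$, all increments are at most $\xi_1$ in absolute value and their conditional variances sum to at most $\xi_1^2$. Using $e^x\le1+x+x^2$ for $|x|\le1$, we get $\mathbb E_Qe^{|f-\bar f|/\xi_1}\le2e$. As $\xi_1\le\frac12$,
$$\mathbb E_Q\big[e^{|f-\bar f|};\ |f-\bar f|>h\xi_1\big]\le2e^{1-h/2}.$$
Take $h=2L+2\log(1/Q(\mathcal E))=\tilde O(1)$. Both claims now follow from (6). ∎

### 4.2 A local expansion

Put $\operatorname{Mult}(y)=(\sum_i y_i)!\prod_i\lambda_i^{y_i}/y_i!$ and $\Sigma^\circ=\frac1n\sum_{w\ne u,v}\zeta_w\zeta_w^{\mathsf T}$.

**Lemma 8.** Delete $u,v$, and suppose $x_{u\alpha}x_{v\alpha}>0$. Let $\mathcal E_\alpha$ be the event that the two rows of $\omega$ have colour counts $y=x_u-e_\alpha$ and $z=x_v-e_\alpha$. Then
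$$Q(\mathcal E_\alpha)=\operatorname{Mult}(y)\operatorname{Mult}(z)\Big(1+\frac\Psi n+\tilde O\Big(\frac1{n\sqrt{d_\alpha}}\Big)\Big),$$
where
$$\Psi=-\langle\zeta_u,\zeta_v\rangle-\tfrac12\big(\zeta_u^{\mathsf T}\Sigma^\circ\zeta_u+\zeta_v^{\mathsf T}\Sigma^\circ\zeta_v\big)-|\zeta_u+\zeta_v|^2+\sum_i\Sigma^\circ_{ii}\frac{x_{ui}+x_{vi}}{2d_i}.$$
The probability that the first row has counts $y$ is $\operatorname{Mult}(y)(1+\tilde O(1/n))$. Both probabilities are at least $e^{-\tilde O(1)}$.

*Proof.* Put $m=n-2$. We need $[s^yt^z]\prod_wG_w$, where $G_w=\sum_{i,j}Q(\omega_w=(i,j))s_it_j$. Set
$$S=\sum_i\lambda_is_i,\qquad \hat s_i=\sqrt{d_i}\,(s_i/S-1),$$
and define $T,\hat t$ in the same way from $t$. All inner products below are bilinear.

*The contour.* Let $\pi_i=(y_i+1)/(m+q)$. We use Cauchy's formula on $s_i=(\pi_i/\lambda_i)e^{\mathrm i\theta_i}$, where $|\theta_i|\le\pi$ and, by homogeneity, $\theta_0=0$. We use the analogous contour for $t$. Since $\pi_0$ is bounded below,
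$$|S|^{m-2}\le\exp\Big(-c\sum_{i\ne0}(y_i+1)\theta_i^2\Big).\tag{7}$$
The number $\operatorname{Mult}(y)\prod_i|s_i|^{y_i}$ is the multinomial probability of $y$ with parameters $\pi_i$. By Stirling's formula it has order $\prod_{i\ne0}(y_i+1)^{-1/2}$. The integral of (7) is at most a constant times this. Consequently, an error $\eta|ST|^m$ in the integrand contributes $O(\eta)\operatorname{Mult}(y)\operatorname{Mult}(z)$. A negligible error in the integrand contributes a negligible relative error.

*The main region.* Suppose $(y_i+1)\theta_i^2\le L$ for all $i$, and likewise for $t$. Then $S=1+\tilde O(n^{-1/2})$ and $s_i=1+\tilde O(d_i^{-1/2})$. So $\hat s=\tilde O(1)$, and similarly $\hat t=\tilde O(1)$. Using $\sum_i\sqrt{d_i}\hat s_i=0$, direct substitution gives
$$\frac{G_w}{ST}=\Big(1+\frac{\langle\zeta_w,\hat s\rangle}{n-1}\Big)\Big(1+\frac{\langle\zeta_w,\hat t\rangle}{n-1}\Big)-\sum_i\frac{x_{wi}\hat s_i\hat t_i}{n^2d_i}+\tilde O(n^{-3}).$$
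Take logarithms and use $\sum_{w\ne u,v}\zeta_w=-\zeta_u-\zeta_v$. We obtain
$$\prod_wG_w=(ST)^m\Big(1-\frac Fn+\tilde O(n^{-2})\Big),\tag{8}$$
where
$$F=\langle\zeta_u+\zeta_v,\hat s+\hat t\rangle+\tfrac12\hat s^{\mathsf T}\Sigma^\circ\hat s+\tfrac12\hat t^{\mathsf T}\Sigma^\circ\hat t+\langle\hat s,\hat t\rangle .$$

*The rest of the contour.* Here the polynomial $(ST)^m(1-F/n)$ is negligible by (7). So is $\prod_wG_w$, as follows. The quotient $G_w(s,t)/G_w(|s|,|t|)$ is a characteristic function. Its law gives mass at least $c$ to the column $(0,0)$ and at least $cx_{wi}|s_i|/n$ to the column $(i,0)$. The product of these quotients therefore has modulus at most $\exp(-c'(y_i+1)\theta_i^2)$. The same holds for the angles of $t$. Also $\prod_wG_w(|s|,|t|)=1+o(1)$ by (8).

*The coefficient.* It remains to extract the coefficient of $(ST)^m(1-F/n)$. Write $E_y[P]=[s^y](S^mP)/\operatorname{Mult}(y)$. We have exactly
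$$E_y[s_i/S]=\frac{y_i}{m\lambda_i},\qquad E_y[s_is_j/S^2]=\frac{y_i(y_j-\mathbf 1_{i=j})}{m(m-1)\lambda_i\lambda_j}.$$
Hence
$$E_y[\hat s_i]=\zeta_{ui}+\tilde O(d_\alpha^{-1/2}),\qquad E_y[\hat s_i\hat s_j]=\zeta_{ui}\zeta_{uj}+\frac{\sqrt{d_id_j}}n-\mathbf 1_{i=j}\frac{x_{ui}}{d_i}+\tilde O(d_\alpha^{-1/2}).$$
Since $\Sigma^\circ$ annihilates the vector $(\sqrt{d_i})_i$, the first formula follows.

For the one-row statement, set $t=(1,\dots,1)$ and integrate only over $s$. For the lower bounds, use
$$\operatorname{Mult}(y)\ge n^{-q}\exp\Big(-\sum_i\frac{(y_i-m\lambda_i)^2}{m\lambda_i}\Big)=e^{-\tilde O(1)}.\qquad∎$$

Note that $\operatorname{Mult}(x_u-e_\alpha)=\operatorname{Mult}(x_u)\,x_{u\alpha}/d_\alpha$. Now delete only $u$. By the one-row statement,
$$Q(\Omega\cap\{\omega_v=\alpha\})=(1+\tilde O(1/n))\operatorname{Mult}(x_u)\frac{x_{u\alpha}x_{v\alpha}}{(n-1)d_\alpha}.$$
The last fractions sum over $\alpha$ to $1+\langle\zeta_u,\zeta_v\rangle/(n-1)$. Lemma 7(i) with $\rho=\frac12$ therefore gives
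$$\mathbb P_D(c(uv)=\alpha)=\big(1+\tilde O(n^{-1/2})\big)\frac{x_{u\alpha}x_{v\alpha}}{nd_\alpha}.\tag{9}$$

### 4.3 Refining the ratio

**Lemma 9.** Assume $\mathrm P(\rho)$. Let $D,D'$ be balanced and joined by a run of $h$ moves $(u,v,i)$. Writing $\Delta$ for the change from $D$ to $D'$, we have
$$\Delta\log R=\Delta\varphi+\tilde O\big(n^{-3/2}+hn^{-\rho}(nd_i)^{-1/2}\big).$$

*Proof.* Consider the colours $\alpha$ for which $x_{u\alpha}x_{v\alpha}$ is positive in $D$ or in $D'$. For each of them, delete $u,v$ and take $K_\alpha$, $\bar f_\alpha$ and $g$ from (6) and Lemma 7. These are the same for $D$ and $D'$. Together they define $g$ as a function of the orbit.

By Lemma 6, the two orbit laws have distance $\tilde O(h(nd_i)^{-1/2})$. Lemma 7(ii), applied to each $\mathcal E_\alpha$, then gives
$$\mathbb E_Dg=1+o(1),\qquad \Delta\log\mathbb E_Dg=\tilde O\big(hn^{-\rho}(nd_i)^{-1/2}\big).\tag{10}$$
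By (6), $Z(D)\mathbb E_Dg=\sum_\alpha K_\alpha e^{\bar f_\alpha}Q(\mathcal E_\alpha)$. The numbers
$$k_\alpha=\frac{K_\alpha e^{\bar f_\alpha}\operatorname{Mult}(x_u)\operatorname{Mult}(x_v)}{d_\alpha^2A(D)}$$
are also the same for $D$ and $D'$. Lemma 8 gives
$$R(D)\,\mathbb E_Dg=\sum_\alpha k_\alpha x_{u\alpha}x_{v\alpha}\Big(1+\frac\Psi n+\tilde O\Big(\frac1{n\sqrt{d_\alpha}}\Big)\Big).\tag{11}$$

By Lemmas 7(i) and 8,
$$R(D)\,\mathbb P_D(c(uv)=\alpha)=(1+\tilde O(n^{-1/2}))\,k_\alpha x_{u\alpha}x_{v\alpha},$$
and likewise for $D'$. Lemma 6 gives $R(D')=(1+\tilde O(n^{-1/2}))R(D)$. Comparing with (9), for every colour under consideration,
$$k_\alpha=\big(1+\tilde O(n^{-1/2})\big)\frac{W(D)}{nd_\alpha},\qquad W(D):=\sum_\alpha k_\alpha x_{u\alpha}x_{v\alpha}.\tag{12}$$
In particular, colour $\alpha$ contributes a fraction $\tilde O(d_\alpha/n)$ of $W$. So (11) equals $W(D)(1+\Psi/n+\tilde O(n^{-3/2}))$, and likewise for $D'$.

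Since $x_u+x_v$ is fixed, $\Delta(x_{u\alpha}x_{v\alpha})/d_\alpha=\Delta(\zeta_{u\alpha}\zeta_{v\alpha})=\tilde O(1)$. By (12),
$$\Delta\log W=\frac1n\Delta\langle\zeta_u,\zeta_v\rangle+\tilde O(n^{-3/2}).$$
This cancels the change in the first term of $\Psi/n$. The last two terms of $\Psi$ do not change. Thus
$$\Delta\log\big(R\,\mathbb E_Dg\big)=-\frac1{2n}\Delta\big(\zeta_u^{\mathsf T}\Sigma^\circ\zeta_u+\zeta_v^{\mathsf T}\Sigma^\circ\zeta_v\big)+\tilde O(n^{-3/2}).$$
As $\Sigma=\Sigma^\circ+(\zeta_u\zeta_u^{\mathsf T}+\zeta_v\zeta_v^{\mathsf T})/n$, the main term is $\Delta\varphi+\tilde O(n^{-2})$. Now apply (10). ∎

A single move changes $\varphi$ by $\tilde O(n^{-1}d_i^{-1/2})$. So Lemma 9 with $h=1$ and $\rho=\frac12$ proves $\mathrm P(1)$. With $\rho=1$, it shows that every run changes $\log R-\varphi$ by $\tilde O(n^{-3/2})$. At most $qn$ runs join two balanced matrices with the same column sums. Hence, on all such matrices,
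$$R(D)=\big(1+\tilde O(n^{-1/2})\big)\,C_*\,e^{\varphi(D)},\tag{13}$$
where $C_*$ does not depend on $D$.

It remains to find $C_*$. The weights $A(D)/\binom N{m_0,\dots,m_{q-1}}$ form a probability measure on matrices with the given column sums. It is the law of $n$ independent rows with distribution $\operatorname{Mult}$, conditioned on the column sums being equal to their means. This event has probability at least $n^{-O(1)}$.

For independent rows, $\mathbb E\zeta_v\zeta_v^{\mathsf T}=\Pi:=(\mathbf 1_{i=j}-\sqrt{\lambda_i\lambda_j})_{ij}$, which is a projection of rank $q-1$. Apply Chernoff's bound, and then Hoeffding's inequality to the truncated variables $\zeta_{vi}\zeta_{vj}$. Outside a negligible event, the matrix is balanced and $\Sigma=\Pi+\tilde O(n^{-1/2})$, so $\varphi=\tilde O(n^{-1/2})$. The exceptional event remains negligible after conditioning. Also $\varphi\le q/4$ always. Substituting (13) into (5) gives $C_*=1+\tilde O(n^{-1/2})$. This proves Theorem 3. ∎

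## 5. The second moment and sprinkling

From now on, put $L=n^\varepsilon$ and $K=\lfloor n^{\varepsilon/5}\rfloor$.

**Proposition 10.** Fix $k\ge0$. Let $1\le a\le b\le aK^2$ and $d=a+b\ge3$. Let $(G,C_1,\dots,C_k)$ be a uniform factorisation of type $(d,c_1,\dots,c_k)$, and let $X$ count the $a$-regular spanning subgraphs of $G$. Then
$$\frac{\mathbb EX^2}{(\mathbb EX)^2}=\sqrt{\frac{d-1}{d-2}}\,\exp\Big(-\frac{2d-1}{4(d-1)^2}\Big)+o(1).$$
Let $\nu$ be the uniform law on tuples $(H_1,H_2,G,C_1,\dots,C_k)$, where $H_1,H_2$ are such subgraphs. If $d$ is fixed, then under $\nu$ the empirical distribution of $t_v=\deg_{H_1\cap H_2}(v)$ converges in probability to the hypergeometric law
$$p(t)=\binom at\binom b{a-t}\Big/\binom da .$$

For $\mathcal G(n,d)$ with $d$ fixed, the moment formula is due to Adler and Haber [1]. They also use the overlap sum and the Bernoulli representation that appear below. Here all estimates must be uniform in the degrees.

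*Proof.* The mean and variance of $p$ are
$$\mu=\frac{a^2}d,\qquad \sigma^2=\frac{a^2b^2}{d^2(d-1)}.$$
They satisfy $L^{-1/2}\le\mu\le a/2$ and $\mu/4\le\sigma^2\le\mu$.

We use two classical facts. First, $p$ is the law of a sum of $a$ independent Bernoulli variables [14]. Second, any sum $Y$ of independent Bernoulli variables with variance $V>0$ satisfies, uniformly in the integer $j$ (see [13]),
$$\mathbb P(Y=j)=(2\pi V)^{-1/2}e^{-(j-\mathbb EY)^2/(2V)}+O(1/V).\tag{14}$$

**Step 1: the overlap sum.** Colour the edges of $G$ by their membership in $H_1$ and $H_2$. A tuple becomes a $(k+4)$-colouring whose matrix $D_t$ has rows
$$(t_v,\ a-t_v,\ a-t_v,\ b-a+t_v,\ c_1,\dots,c_k).$$
Put $\tau=\frac1n\sum_vt_v$, so that $n\tau$ is even. Let $Z_0$ and $Z_1$ count the factorisations of types $(d,c_1,\dots,c_k)$ and $(a,b,c_1,\dots,c_k)$. The required ratio is $\sum_tZ(D_t)Z_0/Z_1^2$. Applying Theorem 3 to $Z_0$ and $Z_1$ gives
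$$\frac{\mathbb EX^2}{(\mathbb EX)^2}=e^{-(k+2)/4+o(1)}\sum_tR(D_t)\,\Gamma(\tau)\prod_vp(t_v).\tag{15}$$
Here, with $[x]=(nx-1)!!$,
$$\Gamma(\tau)=\frac{[\tau]\,[a-\tau]^2\,[b-a+\tau]\,[d]}{[a]^2[b]^2}.$$
The summands in (15) are proportional to the law of $t$ under $\nu$. Define
$$I(\tau)=\tau\log\tau+2(a-\tau)\log(a-\tau)+(b-a+\tau)\log(b-a+\tau)+d\log d-2a\log a-2b\log b .$$
For even $j\ge0$, the ratio $(j-1)!!/(j/e)^{j/2}$ lies between positive constants and tends to $\sqrt2$. Therefore $\Gamma(\tau)=O(e^{nI(\tau)/2})$ always, and
$$\Gamma(\tau)=(\sqrt2+o(1))e^{nI(\tau)/2}\quad\text{if }|\tau-\mu|\le\mu/2.$$
Also $I(\mu)=I'(\mu)=0$, and
$$I''(\tau)=\frac1\tau+\frac2{a-\tau}+\frac1{b-a+\tau},\qquad \sigma^2I''(\mu)=\beta:=\frac d{d-1}.$$

**Step 2: the overlap is nearly regular.** Call $t$ *tame* if the entries of $D_t$ satisfy $|\sqrt{x_{ui}}-\sqrt{x_{vi}}|\le\log n$ for all $u,v,i$. We claim that $t$ is tame with $\nu$-probability $1-o(1)$.

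Given the orbit at $u,v$, the law $\nu$ is that of independent flips conditioned on $x_u-x_v$ being a multiple of $(1,-1,-1,1,0,\dots,0)$. This is a fixed homogeneous linear system in the $B_{ij}$. For each pattern of signs and parities, Dickson's lemma shows that only finitely many integer solutions are coordinatewise minimal in absolute value. So the actual solution $B$ dominates a solution with the same parities and entries $O(1)$. By (1), the conditioning event has probability at least $n^{-O(1)}$. Under independent flips, $x_{ui}-x_{vi}$ is a sum of at most $x_{ui}+x_{vi}$ signs. Hoeffding's inequality proves the claim.

We may therefore restrict (15) to tame $t$, at the cost of a factor $1+o(1)$. For tame $t$, each colour with average degree at least $1/L$ has $|\zeta_{vi}|\le L$. If $|\tau-\mu|\le\mu/2$, every colour has average degree at least $1/L$. Then Theorem 3 applies, and in particular $R(D_t)=O(1)$.

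For other tame $t$, merge all colours of average degree below $1/L$ into the most frequent colour. This recolours $m\le2n/L$ edges and gives a matrix $\tilde D$ to which Theorem 3 applies. Listing the recoloured edges shows that $Z(D_t)\le n^{2m}Z(\tilde D)$. Merging cannot increase the multinomials in the numerator of $A$, and it decreases the denominator by a factor at most $(2N)^{2m}$. So $A(\tilde D)\le n^{4m}A(D_t)$. Hence every tame $t$ satisfies
$$R(D_t)\le\exp\big(O(nL^{-1}\log n)\big).\tag{16}$$

**Step 3: tails of the total overlap.** Let $S_n$ be a sum of $n$ independent samples from $p$, and let $J$ be the Cramér rate function of $p$. For $0<\tau<a$, tilt $p(t)$ by $e^{\theta t}$ so that its mean is $\tau$. Then $\theta=J'(\tau)$. The tilted law is again that of a sum of $a$ independent Bernoulli variables. So its variance $V$ satisfies
$$e^{-|\theta|}\sigma^2\le V\le\tau(a-\tau)/a.$$
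Summing the identity $t(b-a+t)p(t)=(a-t+1)^2p(t-1)$ against $e^{\theta t}$ gives
$$e^\theta=\frac{\tau(b-a+\tau)+V}{(a-\tau)^2+V}.$$
This fraction moves monotonically towards $1$ as $V$ increases. With $\kappa=1-1/a$, put
$$\theta_0(\tau)=\log\frac{\tau(b-a+1+\kappa\tau)}{(a-\tau)(a-\kappa\tau)},$$
which corresponds to $V=\tau(a-\tau)/a$. Then $\theta_0$, $\theta$ and $I'(\tau)$ all have the sign of $\tau-\mu$, and $|\theta_0|\le|\theta|\le|I'(\tau)|$. Differentiation gives
$$\theta_0'(\tau)-\tfrac12I''(\tau)\ge\frac{b-a}{2\tau(b-a+\tau)}+\frac\kappa a\ge0 .$$
For $\tau\le3\mu/2$, this lower bound is at least $1/(6\mu)$. Indeed, if $b\ge2a$, its first term is at least $1/(4\tau)$. If $b<2a$, then $a\ge2$ and $\mu>a/3$, so its second term suffices. Integrating twice from $\mu$, and using continuity at the endpoints,
$$J(\tau)-\tfrac12I(\tau)\ge\frac{\min\{|\tau-\mu|,\mu/2\}^2}{12\mu}\qquad(0\le\tau\le a).\tag{17}$$

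By (16), (17) and $\mathbb P(S_n=n\tau)\le e^{-nJ(\tau)}$, the tame terms of (15) with $|\tau-\mu|>\mu/2$ contribute at most
$$n^2\exp\big(O(nL^{-1}\log n)-n\mu/48\big)=o(1).$$
If $|\tau-\mu|\le\mu/2$, then $|\theta|\le|I'(\tau)|=O(1)$, so $V\ge c\mu$. Applying (14) to the tilted sum gives $\mathbb P(S_n=n\tau)=O((n\mu)^{-1/2})e^{-nJ(\tau)}$. The tame terms with this value of $\tau$ therefore contribute
$$O\big((n\mu)^{-1/2}\big)\exp\big(-n(\tau-\mu)^2/(12\mu)\big).$$
Put $x=(\tau-\mu)\sqrt n/\sigma$. It follows that the contribution of $|x|>M$ tends to $0$ when $n\to\infty$ and then $M\to\infty$.

**Step 4: the central terms.** Let $|x|\le M$. By (14),
$$\Gamma(\tau)\,\mathbb P(S_n=n\tau)=\frac{\sqrt2+o(1)}{\sqrt{2\pi n\sigma^2}}\,e^{-(2-\beta)x^2/4}.$$
For independent $t_v\sim p$, Chernoff's bound and Hoeffding's inequality for truncated variables show that, outside a negligible event:

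- $t$ is tame;
- $\frac1n\sum_v(t_v-\mu)^2=(1+o(1))\sigma^2$;
- if $d$ is fixed, the empirical distribution of $t$ is $p+o(1)$.

The exceptional event remains negligible given $S_n=n\tau$. Since $R(D_t)=O(1)$ for tame $t$ in this range, the exceptional terms can be discarded.

For the remaining $t$, the matrix $\Sigma$ has rank one, and its trace is
$$I''(\tau)\cdot\frac1n\sum_v(t_v-\tau)^2=\beta+o(1).$$
So $R(D_t)=\exp((k+3-\beta^2)/4+o(1))$. The values of $x$ have spacing $2/\sqrt{n\sigma^2}=o(1)$. Thus (15) equals
$$\frac{e^{(1-\beta^2)/4}}{2\sqrt\pi}\int_{\mathbb R}e^{-(2-\beta)x^2/4}\,dx+o(1)=\frac{e^{(1-\beta^2)/4}}{\sqrt{2-\beta}}+o(1).$$
This is the stated formula. The discarded terms have vanishing $\nu$-probability, which proves the last assertion. ∎

**Proof of Theorem 1.** We may assume $a\le b$. The merged factorisation has density $X/\mathbb EX$ with respect to the uniform one. If $b\le aK^2$ and $a+b\to\infty$, Proposition 10 gives $\mathbb E(X/\mathbb EX-1)^2\to0$. So the theorem holds, with any bounded number of other factors, whenever the two merged degrees are within a factor $K^2$ of each other.

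Suppose $b>aK^2$, and let $r$ be maximal with $aK^r\le b$. Then $r$ is bounded by an absolute constant. Put $s_j=aK^j$ for $1\le j<r$, and $s_r=b$. Put $b_1=s_1$ and $b_j=s_j-s_{j-1}$ for $j\ge2$. Every $nb_j$ is even. For large $n$, all the ratios
$$b_1/a,\qquad b_j/s_{j-1},\qquad b_j/(a+s_{j-1})\qquad(2\le j\le r)$$
lie in $[1,K^2]$.

Take a uniform factorisation of type $(a,b_1,\dots,b_r,c_1,\dots,c_k)$ and apply the proved case repeatedly, in two orders.

- Merging $b_1,b_2,\dots,b_r$ in turn gives a law within $o(1)$ of uniform of type $(a,b,c_1,\dots,c_k)$.
- Merging $a,b_1,\dots,b_r$ in turn gives a law within $o(1)$ of uniform of type $(a+b,c_1,\dots,c_k)$.

The second factorisation is obtained from the first by merging its first two factors. The triangle inequality completes the proof. ∎

## 6. Proof of Theorem 2

We may assume $1\le d_1<d_2\le n-2$, and we may pass to subsequences. It suffices to construct a random pair $H\subseteq G$ whose marginals are within $o(1)$ of $\mathcal G(n,d_1)$ and $\mathcal G(n,d_2)$. Maximal couplings then correct the marginals.

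Suppose $d_2\to\infty$ and $n-d_1\to\infty$. Take a uniform factorisation $(H,B,C)$ of type $(d_1,d_2-d_1,n-1-d_2)$. By Theorem 1, both $G=H\cup B$ and $K_n\setminus H=B\cup C$ are asymptotically uniform, as required.

After taking complements if necessary, the remaining case is that $a=d_1$ and $d=d_2$ are fixed, with $1\le a<d$ and $d\ge3$. Put $b=d-a$. In a uniform pair $H\subseteq G$, the law of $G$ is biased by its short cycles, as in small subgraph conditioning [15]. We remove this bias by reweighting only the cycles that are not contained in $H$.

**Coloured cycles.** Give each vertex $d$ coloured points, with an even number of points of each colour in total. Match the points of each colour uniformly and independently. Suppose that a uniform ordered pair of distinct points at a uniform vertex has colours $(i,j)$ with limiting probability $\pi_iP_{ij}$, where all $\pi_i>0$ and $P$ is stochastic. For a cyclic word $\chi$ of length $k$, put
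$$P(\chi)=\prod_{l=1}^kP_{\chi_l\chi_{l+1}},\qquad \Lambda_k=\frac{(d-1)^k}{2k}.$$
Classify cycles of bounded length by their colour words, up to rotation and reflection. Then their counts converge jointly to independent Poisson variables. The mean for a class of length $k$ is $\Lambda_k\sum P(\chi)$, summed over the words in the class.

This is the usual factorial moment computation [15]. Each vertex of a rooted oriented cycle offers $nd(d-1)\pi_{\chi_l}P_{\chi_l\chi_{l+1}}+o(n)$ choices. Each edge is present with probability $(1+o(1))/(nd\pi_{\chi_l})$. Vertex-disjoint cycles contribute multiplicatively. Unions of distinct intersecting cycles have more edges than vertices and contribute $O(1/n)$.

Conditioning on having no cycles of length $1$ or $2$ gives the uniform simple coloured graph. It leaves the limit for $k\ge3$ unchanged.

**The weights.** For a uniform pair $H\subseteq G$, with colours $H$ and $B=G\setminus H$,
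$$P=\frac1{d-1}\begin{pmatrix}a-1&b\\a&b-1\end{pmatrix}.$$
Its eigenvalues are $1$ and $-1/(d-1)$. So the words of length $k$ satisfy $\sum_\chi P(\chi)=1+\delta_k$, where $\delta_k=(-1/(d-1))^k$. The all-$H$ word contributes $h_k=((a-1)/(d-1))^k$. For $k\ge3$, set
$$r_k=\frac{1-h_k}{1+\delta_k-h_k}>0.$$
Let $r(\chi)=1$ for the all-$H$ word and $r(\chi)=r_k$ for the other words. Then $\sum_\chi P(\chi)r(\chi)=1$.

Fix $\ell\ge3$ and $M\ge1$. Let $Y_k$ count the $k$-cycles of $G$ not contained in $H$. Sample $(H,G)$ with probability proportional to
$$F(H,G)=\min\Big\{M,\ \prod_{k=3}^\ell r_k^{Y_k}\Big\}.$$

**The law of $H$.** Use the pairing model with three colours $H,B_1,B_2$ of degrees $a,b,b$. Let $F_j$ equal $F(H,H\cup B_j)$ if $H\cup B_j$ has no cycle of length $1$ or $2$ using a $B_j$-edge, and $0$ otherwise. The bounded variables $F_1$, $F_2$ and $\mathbf 1_{H\text{ simple}}$ depend on disjoint families of cycle classes. So they are asymptotically independent.

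Condition on $H$ being simple. Then $\mathbb EF_1$ tends to some $c>0$, and
$$\mathbb E\big[\mathbb E(F_1\mid H)^2\big]=\mathbb E(F_1F_2)\to c^2.$$
So $\mathbb E(F_1\mid H)\to c$ in $L^2$. The density of our sampled $H$ with respect to $\mathcal G(n,a)$ is proportional to $\mathbb E(F_1\mid H)$. Hence $H$ is asymptotically uniform, for all fixed $\ell$ and $M$.

**The law of $G$.** Its density with respect to $\mathcal G(n,d)$ is $\tilde X/\mathbb E\tilde X$, where $\tilde X(G)=\sum_HF(H,G)$. Let $X$ count the $a$-regular spanning subgraphs of $G$. In the following limits, $n\to\infty$ and then $M\to\infty$. The Poisson limit and monotone convergence give
$$\frac{\mathbb E\tilde X}{\mathbb EX}\to\exp\Big(\sum_{k=3}^\ell\Lambda_k\sum_\chi P(\chi)(r(\chi)-1)\Big)=\exp\Big(-\sum_{k=3}^\ell\Lambda_k\delta_k\Big).$$

Next, $\mathbb E\tilde X^2/\mathbb EX^2=\mathbb E_\nu[F(H_1,G)F(H_2,G)]$. Apply Proposition 10, replacing each $H_j$ by $G\setminus H_j$ if $a>b$. It shows that, under $\nu$, the empirical distribution of the colour degrees converges to that produced by two independent uniform $a$-subsets of $d$ points. Given the colour degrees, the four-coloured graph is uniform. So the Poisson limit applies with transition matrix $P\otimes P$, and
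$$\frac{\mathbb E\tilde X^2}{\mathbb EX^2}\to\exp\Big(\sum_{k=3}^\ell\Lambda_k\big(1-(1+\delta_k)^2\big)\Big).$$
Since $\Lambda_k\delta_k^2=1/(2k(d-1)^k)$, the moment formula of Proposition 10 says that $\mathbb EX^2/(\mathbb EX)^2\to\exp(\sum_{k\ge3}\Lambda_k\delta_k^2)$. Combining the three limits,
$$\frac{\mathbb E\tilde X^2}{(\mathbb E\tilde X)^2}\to\exp\Big(\sum_{k>\ell}\frac1{2k(d-1)^k}\Big).$$
This tends to $1$ as $\ell\to\infty$. So for every $\eta>0$, suitable $\ell$ and $M$ put both marginals within $\eta$ of uniform for all large $n$. Letting $\eta\to0$ slowly proves Theorem 2. ∎
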